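# Beyond the $\varepsilon^{-d/4}$ Barrier for Nearest Neighbors, Closest Pairs and Diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** In fixed dimension $d$, the best known data structures for $(1+\varepsilon)$-approximate nearest neighbor search have a product of space per point and query time of about $\varepsilon^{-d/2}$. We reduce this product to its cube root: space and preprocessing about $n\varepsilon^{-d/12}$ suffice for query time about $\varepsilon^{-d/12}$. As a consequence, the worst-case cost per point of approximating the bichromatic closest pair, the diameter and the minimum bottleneck spanning tree falls from about $\varepsilon^{-d/4}$ to about $\varepsilon^{-d/12}$. With near-linear space, we reduce the query time from about $\varepsilon^{-d/2}$ to about $\varepsilon^{-d/4}$. The main tool is a bound on chains of Macbeath-type regions, proved with Plancherel's theorem. An octonion construction shows that, for the covers underlying our method, the constant $1/12$ cannot be lowered below $1/12.5$.

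## 1. Introduction

Throughout, $P$ is a set of $n$ points in $\mathbb R^d$ and $0<\varepsilon\le 1/2$. The dimension $d\ge2$ is fixed, and $\alpha>0$ is an arbitrarily small constant. Hidden constants may depend on $d$ and $\alpha$. We use the real RAM with the usual grid and quadtree operations.

### 1.1 Previous results

**Nearest neighbors.** Arya, Malamatos and Mount [AMM09] achieved space $O(n\log\frac1\varepsilon)$ with query time $O(\log n+\varepsilon^{-(d-1)/2})$. The best known tradeoff is due to Arya, da Fonseca and Mount [AFM17a]. It has space $O(nm)$ and query time $O(\log n+\varepsilon^{-d/2}/m)$, for $\log\frac1\varepsilon\le m\le \varepsilon^{-d/2}/\log\frac1\varepsilon$.

**Bichromatic closest pair.** Arya and Chan [AC14] obtained time roughly $n\varepsilon^{-d/3}$. Arya, da Fonseca and Mount [AFM17b] improved this to expected time $O(n\varepsilon^{-d/4-\alpha})$, with an extra factor $\log n$ for the minimum bottleneck spanning tree. Chan [Cha17] independently obtained similar bounds using Chebyshev polynomials. See [HHSY26] for a recent account.

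**Diameter and width.** The diameter can be approximated in time $O(n\log\frac1\varepsilon+\varepsilon^{-(d-1)/2-\alpha})$ [AFM17b]; see also [Cha17]. The same bound holds for the width and for Minkowski sums [AFM18], by a reduction to directional width queries. For the diameter, even the better of this algorithm and exact computation costs $\varepsilon^{-d/4+O(1)}$ per point when $n\approx\varepsilon^{-d/4}$.

To my knowledge these are the best known bounds. Two quite different methods thus stop at the exponent $d/4$.

### 1.2 New results

Put
$$V(\lambda)=\frac{\lambda(1-\lambda)}{1+2\lambda(1-\lambda)}.$$
Call $(s,t)\in[0,1]^2$ *admissible* if $\lambda s+(1-\lambda)t\ge V(\lambda)$ for all $\lambda\in[0,1]$.

Since $V\le1/6$, the pair $(1/6,1/6)$ is admissible. By Cauchy–Schwarz, so is every pair with $\sqrt s+\sqrt t\ge1$. The previous tradeoff corresponds to the line $s+t=1$, so part (a) below improves it at every interior point.

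**Theorem 1 (nearest neighbors).** There are deterministic data structures for Euclidean $(1+\varepsilon)$-approximate nearest neighbor queries with the following worst-case bounds.

* **(a)** For any fixed admissible $(s,t)$: space $O(n\varepsilon^{-sd/2-\alpha})$, preprocessing time $O(n\log n+n\varepsilon^{-sd/2-\alpha})$, and query time $O(\log n+\varepsilon^{-td/2-\alpha})$. In particular, space $O(n\varepsilon^{-d/12-\alpha})$ allows query time $O(\log n+\varepsilon^{-d/12-\alpha})$.
* **(b)** Space $O(n\log\frac1\varepsilon)$, preprocessing time $O(n\log n)+n\varepsilon^{-O(d)}$, and query time $O(\log n+\varepsilon^{-d/4-\alpha})$.

**Theorem 2 (static problems).** Let $T=n\varepsilon^{-d/12-\alpha}$. One can $(1+\varepsilon)$-approximate:

* the diameter, deterministically in time $O(T)$;
* the bichromatic closest pair, in expected time $O(T)$;
* the bichromatic closest pair, the Hausdorff distance of two point sets, and the minimum bottleneck spanning tree, deterministically in time $O(n\log n+T)$.

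Both theorems follow from a result on the query primitive used in [AFM18]. Write
$$w_P(u)=\max_{p\in P}\langle p,u\rangle-\min_{p\in P}\langle p,u\rangle .$$
A *maximizer* of $u$ is a point attaining the maximum. An *$\varepsilon$-extreme query* $u$ asks for a point $p\in P$ with $\langle p,u\rangle$ within $\varepsilon w_P(u)$ of the maximum.

**Theorem 3 (extreme points).** Let $\gamma=(d-1)/2$. There are deterministic data structures for $\varepsilon$-extreme queries with:

* **(a)** space and preprocessing time $O(n\varepsilon^{-s\gamma-\alpha})$ and query time $O(\varepsilon^{-t\gamma-\alpha})$, for any fixed admissible $(s,t)$;
* **(b)** space $O(n)$, preprocessing time $n\varepsilon^{-O(d)}$, and query time $O(\varepsilon^{-\gamma/2-\alpha})$.

Part (a) is based on the following kind of set family. An *$(\varepsilon,A,B)$-cover* of $P$ is a family of subsets of $P$ with two properties:

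1. Every point lies in at most $A$ of the sets.
2. For every $u$, there are at most $B$ sets $F$, each with $w_F(u)\le\varepsilon w_P(u)$, that together contain all maximizers of $u$.

**Theorem 4 (covers).** Every $P$ has a cover with $A,B=O(\varepsilon^{-(d-1)/12-\alpha})$. Conversely, for every $\varepsilon$ there is a set $P$ all of whose covers satisfy $AB=\Omega(\varepsilon^{-4\lfloor (d-1)/25\rfloor})$.

The optimal exponent of $\max(A,B)$ therefore lies between $d/12.5-O(1)$ and $d/12$. This lower bound concerns covers, not arbitrary algorithms. Our hidden constants are large, and we do not improve the time for the minimum width.

### 1.3 Approach

Consider the bipartite graph joining points to the directions in which they are almost extreme. At precision $\delta$, after merging similar vertices, it has at most $M\approx\delta^{-\gamma}$ edges. Section 2 proves more: there is a family of rectangles of almost-extreme pairs, of *total area* $O(M)$, that contains every 4-cycle of the graph.

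Section 3 turns this into a dichotomy. If the degrees are small, stars cover the graph cheaply. If they are large, few of the rectangles pass through a typical edge, and this gives a different cheap cover. Section 4 applies the dichotomy recursively while balancing space against query time.

Several ingredients have precedents. Our nets are versions of the Macbeath-region nets of [AFM17a, AM18]. Reciprocal volumes of primal and dual regions appear in [AAFM22]. Recursion with affine rescaling is used in [AFM17b]. The balancing step is Blackwell's approachability argument [Bla56]. The search for large rectangles in a low-rank matrix is in the spirit of work on the log-rank conjecture [Lov16].

## 2. Counting chains

Fix $D\ge2$ and $L\ge1$, and put $\Lambda=2D$. For $0<\delta\le1$, a *$\delta$-system* is a pair of finite nonempty sets $\mathcal X,\mathcal Y\subset\mathbb R^D$ such that
$$1\le|x|,|y|\le L\quad\text{and}\quad\langle x,y\rangle\ge\delta\qquad\text{for all }x\in\mathcal X,\ y\in\mathcal Y.$$

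Write $y\preceq z$ if $\langle x,y\rangle\le\langle x,z\rangle$ for all $x\in\mathcal X$. Two points $y,z\in\operatorname{conv}\mathcal Y$ are *close* if $y\preceq\Lambda z$ and $z\preceq\Lambda y$. Closeness in $\operatorname{conv}\mathcal X$ is defined symmetrically.

A set is *separated* if no two distinct elements are close. A *net* of a finite set is a maximal separated subset. Every element of the set is close to some element of its net.

**Lemma 5 (chain bound).** Let $X\subseteq\mathcal X$, $Y\subseteq\mathcal Y$ and $Z\subset\operatorname{conv}\mathcal Y$ be finite separated sets, and let $\kappa\ge1$. For $z\in Z$ put
$$X_z=\{x\in X:\langle x,z\rangle\le\kappa\delta\},\qquad Y_z=\{y\in Y:y\preceq\kappa z\}.$$
Then
$$\sum_{z\in Z}|X_z|\,|Y_z|=O(\delta^{-(D-2)/2}),$$
where the constant depends only on $D$, $L$ and $\kappa$.

The proof uses two lemmas. In both, $K$ and $K^*$ are mutually dual closed convex cones in $\mathbb R^D$ with nonempty interiors, and $a\le_K b$ means $b-a\in K$. Both lemmas also hold with the cones exchanged.

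The first is a relative of the classical $L^2$ bound for the Laplace transform.

**Lemma 6.** Let $f\ge0$ be bounded, measurable and compactly supported in $K^*$. For every $T>0$,
$$\int_K\Big(\int f(a)\,\mathbf 1[\langle a,v\rangle\le T]\,da\Big)^2dv\le C_D\,T^D\,\|f\|_2^2 .$$

*Proof.* Take a smooth, compactly supported, nonnegative function on $\mathbb R$ that equals $1$ on $[0,1]$. Add to it a smooth function supported in $[-2,-1]$, chosen so that the sum $\psi$ has vanishing moments of orders $0,\dots,D-1$. This is possible because the monomials are linearly independent on $[-2,-1]$.

By Fourier inversion, $\psi(r)=\int\chi(\tau)e^{i\tau r}d\tau$, where $\chi$ is a Schwartz function with $\chi(\tau)=O(|\tau|^D)$ near $0$.

Let $\hat f(\xi)=\int f(a)e^{i\langle a,\xi\rangle}da$. For $v\in K$ we have $\langle a,v\rangle\ge0$ on the support of $f$. Hence the inner integral in the statement is at most
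$$\int f(a)\,\psi(\langle a,v\rangle/T)\,da=\int\chi(\tau)\,\hat f(\tau v/T)\,d\tau .$$
By Minkowski's inequality and Plancherel's theorem, the $L^2(\mathbb R^D)$ norm of the right side, as a function of $v$, is at most
$$(2\pi T)^{D/2}\,\|f\|_2\int|\chi(\tau)|\,|\tau|^{-D/2}d\tau .$$
The last integral is finite. ∎

**Lemma 7.** For each $z\in\operatorname{int}K$ there are parallelepipeds $\Pi_z\subset K$ and $\Pi_z^*\subset K^*$ such that:

1. $\operatorname{vol}\Pi_z\cdot\operatorname{vol}\Pi^*_z=D^{-D}$.
2. Every $a\in\Pi_z$ satisfies $z/2\le_K a\le_K 3z/2$.
3. Every $b\in\Pi^*_z$ satisfies $\langle b,z\rangle\le2D$.
4. If $\Pi_z$ meets $\Pi_{z'}$, or $\Pi^*_z$ meets $\Pi^*_{z'}$, then $z\le_K\Lambda z'$ and $z'\le_K\Lambda z$.

*Proof.* The set $\Sigma=\{\xi\in K^*:\langle\xi,z\rangle=1\}$ is compact, generates $K^*$, and spans $\mathbb R^D$. Choose $\xi_1,\dots,\xi_D\in\Sigma$ with maximum absolute determinant. By Cramer's rule, every $\xi\in\Sigma$ is a linear combination of the $\xi_i$ with coefficients in $[-1,1]$. Therefore
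$$|\langle\xi,v\rangle|\le\sum_i|\langle\xi_i,v\rangle|\qquad(\xi\in\Sigma,\ v\in\mathbb R^D).\tag{1}$$
Define
$$\Pi_z=z+\Big\{v:|\langle\xi_i,v\rangle|\le\tfrac1{2D}\text{ for all }i\Big\},\qquad \Pi_z^*=\Big\{\sum_i c_i\xi_i:1\le c_i\le2\Big\}.$$
Properties 1 and 3 are immediate, and property 2 follows from (1).

If $\Pi_z$ meets $\Pi_{z'}$, property 2 gives $z'\le_K3z$. If $b\in\Pi_z^*\cap\Pi^*_{z'}$, then (1) gives $\langle\xi,z'\rangle\le\langle b,z'\rangle\le2D$ for all $\xi\in\Sigma$, so $z'\le_K2Dz$. Exchanging $z$ and $z'$ completes the proof of property 4. ∎

*Proof of Lemma 5.* **Step 1: the cones.** Let $\rho=\delta/(2L)$. Let $K^*$ be the convex cone generated by the vectors $x+a$ with $x\in\mathcal X$ and $|a|\le\rho$, and let $K$ be its dual. For such a generator and any $y\in\operatorname{conv}\mathcal Y$,
$$\tfrac12\langle x,y\rangle\le\langle x+a,y\rangle\le\tfrac32\langle x,y\rangle.\tag{2}$$
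The generators form a compact set in an open halfspace, so $K^*$ is closed. Since $|x+a|\le2L$, the cone $K$ contains the ball of radius $\rho/2$ about every $y\in\operatorname{conv}\mathcal Y$. By definition, $K^*$ contains such a ball about every $x\in\mathcal X$.

By (2), $y\preceq\kappa z$ implies $y\le_K3\kappa z$ for $y,z\in\operatorname{conv}\mathcal Y$. In the other direction, each cone order implies the corresponding order $\preceq$, because $\mathcal X\subset K^*$ and $\mathcal Y\subset K$. By Lemma 7(4), within each of $X$, $Y$ and $Z$ the cells $\Pi$ are therefore pairwise disjoint, and so are the cells $\Pi^*$.

**Step 2: a second-moment bound.** We claim that for all $T>0$,
$$\int_K\big|\{x\in X:\langle x,v\rangle\le T\}\big|^2dv=O(T^D\delta^{1-D}).\tag{3}$$

Let $f=\sum_{x\in X}\mathbf 1_{\Pi_x}/\operatorname{vol}\Pi_x$, which is supported in $K^*$. By Lemma 7(2), the cardinality in (3) is at most $\int f(a)\mathbf 1[\langle a,v\rangle\le 3T/2]\,da$. By Lemma 6, it suffices to show that $\|f\|_2^2=O(\delta^{1-D})$. Disjointness and Lemma 7(1) give
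$$\|f\|_2^2=\sum_{x\in X}\frac1{\operatorname{vol}\Pi_x}=D^D\operatorname{vol}\Big(\bigcup_{x\in X}\Pi_x^*\Big).$$

Let $b\in\Pi_x^*\subset K$, so that $0\le\langle b,x\rangle\le2D$. Since $x-\frac\rho2\frac b{|b|}\in K^*$, we have $|b|\le4D/\rho$. Since $|x|\ge1$, the point $b$ is within distance $2D$ of the hyperplane $x^\perp$, and this hyperplane misses $\operatorname{int}K$.

Thus $b$ lies in the convex body $K\cap\{|v|\le4D/\rho\}$, within distance $2D$ of its boundary. This body has surface area $O(\delta^{1-D})$. The volume of an inner shell of a convex body is at most its thickness times the surface area. This proves (3).

The same argument proves (3) with $Y$ and $K^*$ in place of $X$ and $K$.

**Step 3: Cauchy–Schwarz.** If $a\in\Pi_z$, then every $x\in X_z$ satisfies $\langle x,a\rangle\le3\kappa\delta/2$. If $b\in\Pi^*_z$, then every $y\in Y_z$ satisfies $\langle b,y\rangle\le6D\kappa$. By disjointness and the two forms of (3),
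$$\sum_z|X_z|^2\operatorname{vol}\Pi_z=O(\delta),\qquad\sum_z|Y_z|^2\operatorname{vol}\Pi^*_z=O(\delta^{1-D}).$$
Cauchy–Schwarz and Lemma 7(1) now give $\sum_z|X_z||Y_z|=O(\delta^{1-D/2})$. ∎

## 3. Covering by rectangles

A *rectangle* in $X\times Y$ is a pair of subsets, written $R=X_R\times Y_R$. Its area is $|X_R||Y_R|$. The *loads* $(A,B)$ of a family of rectangles are the largest number of sides $X_R$ containing one $x$, and the largest number of sides $Y_R$ containing one $y$. We write $N(\cdot)$ for neighborhoods in a graph.

**Lemma 8.** Let $E\subseteq X\times Y$ be a bipartite graph, and let $\mathcal R$ be a family of rectangles of total area at most $M$, where $M\ge2$. Suppose that for all $y,y'\in Y$, possibly equal, some rectangle $R=R(y,y')\in\mathcal R$ satisfies
$$y,y'\in Y_R\quad\text{and}\quad N(y)\cap N(y')\subseteq X_R .$$
Suppose also that the same holds with $X$ and $Y$ exchanged.

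Then $E$ splits into $O(\log^4M)$ pieces with the following property. Each piece has four covers by subrectangles of members of $\mathcal R$, all with loads in $[1,M]$, and for every $\lambda\in[0,1]$ one of the four satisfies
$$A^\lambda B^{1-\lambda}=O(M^{V(\lambda)}\log M).$$
The constants are absolute.

*Proof.* Delete isolated vertices. Let $m(x,y)$ be the number of rectangles of $\mathcal R$ containing $(x,y)$. Every edge has $m\ge1$, so $|E|\le M$.

Put $W(x)=\sum_ym(x,y)$ and $W(y)=\sum_xm(x,y)$. Partition $X$ and $Y$ into classes according to $\lfloor\log_2W\rfloor$. For classes $X'$ and $Y'$ we have
$$W(x)\le 2M/|X'|\quad(x\in X'),\qquad W(y)\le2M/|Y'|\quad(y\in Y').$$

Let $G=E\cap(X'\times Y')$. For powers of two $r$ and $q$, form a piece from the edges $(x,y)$ of $G$ with
$$r\le\deg_Gx<2r\quad\text{and}\quad q\le\deg_Gy<2q .$$
There are $O(\log^4M)$ pieces. Fix a nonempty one.

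*Covers 1 and 2.* Every star of $E$ lies in a member of $\mathcal R$. The stars of the piece centered in $X'$ have loads at most $(1,2q)$. Those centered in $Y'$ have loads at most $(2r,1)$. One of these two covers satisfies
$$A^\lambda B^{1-\lambda}\le2\min(q^{1-\lambda},r^\lambda)\le2(qr)^{\lambda(1-\lambda)}.\tag{4}$$

*Cover 3.* Let $x\in X'$ be a vertex of the piece. By Markov's inequality, at least $r/2$ of its neighbors $y'$ in $G$ satisfy
$$m(x,y')\le\frac{2W(x)}r\le\frac{4M}{r|X'|}.$$
Since $|X'|\le M$, the greedy hitting set algorithm finds a set $H\subseteq Y'$ of size $O(|Y'|\log M/r)$ containing such a neighbor $\pi(x)$ of every such $x$.

For each $R\in\mathcal R$ and each $y'\in H\cap Y_R$, take the rectangle
$$\{x\in X_R:\pi(x)=y'\}\times\{y\in Y:R(y,y')=R\}\ \subseteq R.$$
These rectangles cover the piece. Indeed, if $(x,y)$ is an edge of the piece and $y'=\pi(x)$, then $x\in N(y)\cap N(y')\subseteq X_{R(y,y')}$.

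Each $x$ occurs in at most $m(x,\pi(x))$ of the rectangles. Each $y$ occurs at most once for each $y'\in H$. Hence
$$A_3=O\Big(\frac M{r|X'|}\Big),\qquad B_3=O\Big(\frac{|Y'|\log M}r\Big).$$

*Cover 4.* The symmetric construction gives
$$A_4=O\Big(\frac{|X'|\log M}q\Big),\qquad B_4=O\Big(\frac M{q|Y'|}\Big).$$
Both $A_3A_4$ and $B_3B_4$ are $O(M\log M/(qr))$. So one of covers 3 and 4 satisfies
$$A^\lambda B^{1-\lambda}=O\Big(\sqrt{M\log M/(qr)}\Big).\tag{5}$$

If $qr\le M^{1/(1+2\lambda(1-\lambda))}$, use (4). Otherwise use (5). In both cases the claimed bound follows. Discarding redundant rectangles makes all loads at most $|E|\le M$. ∎

Call a pair $(x,y)$ of a $\delta$-system *tight* if $\langle x,y\rangle\le L\delta$.

**Lemma 9.** There is a constant $C=C(D,L)\ge2$ such that the following holds with $M=C\delta^{-(D-2)/2}$. The tight pairs of any $\delta$-system split into at most $J=C\log^4M$ pieces, each having four covers by rectangles in $\mathcal X\times\mathcal Y$, such that:

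* every pair in every rectangle satisfies $\langle x,y\rangle\le C\delta$;
* all loads lie in $[1,M]$;
* for each piece and each $\lambda\in[0,1]$, one of the four covers satisfies $A^\lambda B^{1-\lambda}\le\Gamma M^{V(\lambda)}$, where $\Gamma=C\log M$.

*Proof.* Take nets $X\subseteq\mathcal X$ and $Y\subseteq\mathcal Y$, and map each element of $\mathcal X$ and $\mathcal Y$ to one close net element. Tight pairs map into
$$E=\{(x,y)\in X\times Y:\langle x,y\rangle\le\Lambda^2L\delta\}.$$

Let $Z$ be a net of the set of midpoints $(y+y')/2$ with $y,y'\in Y$. Put $\kappa=\Lambda^3L$ and consider the rectangles $X_z\times Y_z$ of Lemma 5. Suppose $z$ is close to $(y+y')/2$. Then $y,y'\preceq2\Lambda z$, so $y,y'\in Y_z$. Also, every $x\in N(y)\cap N(y')$ satisfies $\langle x,z\rangle\le\kappa\delta$, so $x\in X_z$.

Add the symmetric family built from midpoints in $X$. By Lemma 5, the resulting family satisfies the hypotheses of Lemma 8 with $M=O(\delta^{-(D-2)/2})$. Every pair in these rectangles has $\langle x,y\rangle\le\kappa^2\delta$.

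Pull the pieces and covers of Lemma 8 back to $\mathcal X\times\mathcal Y$. This does not increase the loads, and it increases inner products by a factor of at most $\Lambda^2$. ∎

## 4. The tradeoff: proof of Theorem 3(a)

From now on $D=d+1$, so that $(D-2)/2=\gamma$. The constant $L$ is sufficiently large in terms of $d$.

### 4.1 Normalization

Let $S\subset\mathbb R^d$ be finite and nonempty. Choose $p_0\in S$. Then repeatedly choose $p_i\in S$ farthest from $\operatorname{aff}(p_0,\dots,p_{i-1})$, until the chosen points affinely span $S$. Write each $p\in S$ as
$$p=p_0+\sum_ia_i(p)(p_i-p_0).$$
Among the vectors $p-p_0$, the vector $p_i-p_0$ has the largest absolute component in the $i$th Gram–Schmidt direction. Hence $|a_i(p)|\le1+\sum_{j>i}|a_j(p)|$. After padding with zeros, we have $a(p)\in[-2^d,2^d]^d$. All of this takes $O(|S|)$ time.

For a query $u$, put $u'_i=\langle p_i-p_0,u\rangle$, again padded with zeros, and let $\sigma=\|u'\|_\infty$. Then $\sigma\le w_S(u)$, and $\sigma=0$ exactly when $w_S(u)=0$. If $\sigma>0$, put $\hat u=u'/\sigma$. Define the *deficit*
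$$g(p,v)=\max_{p'\in S}\langle a(p'),v\rangle-\langle a(p),v\rangle.$$
Then
$$\max_{p'\in S}\langle p',u\rangle-\langle p,u\rangle=\sigma\, g(p,\hat u)\le w_S(u)\,g(p,\hat u).\tag{6}$$

### 4.2 The tree

Let $\delta$ be a small constant, chosen below, with $1/\delta$ an integer. Each node of the tree has a nonempty set $S\subseteq P$ and stores its normalizing points $p_i$. The root has $S=P$.

At a node, round $a(p)$ to the nearest point $\bar a(p)\in\delta\mathbb Z^d$. For $p\in S$, and for $v\in\delta\mathbb Z^d$ with $\|v\|_\infty=1$, define
$$x(p)=(\bar a(p),1),\qquad y(v)=\Big(-v,\ \delta+\max_{p\in S}\langle\bar a(p),v\rangle\Big).$$
These vectors form a $\delta$-system. If $v$ is the rounding of $\hat u$, then
$$|\langle x(p),y(v)\rangle-g(p,\hat u)|\le L\delta .\tag{7}$$

The system is determined by a subset of a fixed finite grid. The pieces and covers of Lemma 9, for all possible systems, can therefore be stored in a table of constant size.

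For each piece, select one of its four covers by the rule in Section 4.3. For each rectangle $R$ of each selected cover, create a child with set $\{p\in S:x(p)\in X_R\}$, provided this set is nonempty. Put $\theta=(C+L)\delta$, and stop at depth $h=\lceil\ln\varepsilon/\ln\theta\rceil$. Processing a node takes $O(|S|)$ time.

A query $u$ starts at the root. It *terminates* at a node if the depth is $h$ or if $w_S(u)=0$. Otherwise it computes $v$ and visits every child whose rectangle has $y(v)\in Y_R$. This takes constant time per visited node.

By (7), a maximizer $p$ of $u$ in $S$ gives a tight pair $(x(p),y(v))$, so $p$ belongs to a visited child. By (6), (7) and Lemma 9, every visited child $S'$ satisfies $w_{S'}(u)\le\theta\,w_S(u)$.

Consequently, the terminal nodes together contain all maximizers of $u$ in $P$, and each has $w_S(u)\le\varepsilon w_P(u)$. The query returns the best of their stored points $p_0$, which is a correct answer.

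### 4.3 Selecting the covers

A single cover may have very unequal loads. We balance them along each path of the tree.

Define the *excess* of a cover with loads $(A,B)$ as
$$e=\Big(\ln\frac A{\Gamma M^s},\ \ln\frac B{\Gamma M^t}\Big).$$
Its norm is at most a constant $\Delta$, which depends on $\delta$.

Each node carries a vector $\zeta\in\mathbb R^2_{\ge0}$, equal to $0$ at the root. Choose $\lambda\in[0,1]$ so that $\zeta$ is a multiple of $(\lambda,1-\lambda)$. By Lemma 9 and admissibility, each piece has a cover with
$$\lambda e_1+(1-\lambda)e_2\le\big(V(\lambda)-\lambda s-(1-\lambda)t\big)\ln M\le0.$$
Select this cover. Give its children the vector $\zeta'=\max(\zeta+e,0)$, with the maximum taken coordinatewise.

Since $\langle\zeta,e\rangle\le0$, we have $|\zeta'|^2\le|\zeta|^2+\Delta^2$. Thus $|\zeta|\le\Delta\sqrt j$ at depth $j$. Moreover, $\zeta$ is coordinatewise at least the sum of the excesses along the path from the root. The loads along every path of length $j$ from the root therefore satisfy
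$$\prod A\le(\Gamma M^s)^j\exp(\Delta\sqrt j),\qquad\prod B\le(\Gamma M^t)^j\exp(\Delta\sqrt j).\tag{8}$$

### 4.4 Counting nodes

Fix $p\in P$. Give each node containing $p$ the weight $1/\prod A$, where the product runs over its path from the root. For each piece at a node, the children containing $p$ have total weight at most the weight of that node. The total weight at depth $j$ is thus at most $J^j$.

By (8), the point $p$ lies in at most
$$(J\Gamma M^s)^j\exp(\Delta\sqrt j)$$
nodes of depth $j$. The same argument with weights $1/\prod B$ shows that a query visits at most $(J\Gamma M^t)^j\exp(\Delta\sqrt j)$ nodes of depth $j$.

We have $J\Gamma=O(\log^5(1/\delta))$ and $M=O(\theta^{-\gamma})$, with constants depending only on $d$. Choose $\delta$ so small that
$$\theta\le\tfrac12,\qquad J\Gamma M^s\le\theta^{-s\gamma-\alpha/2},\qquad J\Gamma M^t\le\theta^{-t\gamma-\alpha/2}.$$
Now $\theta^{-h}=O(1/\varepsilon)$ and $(h+1)\exp(\Delta\sqrt h)=O(\varepsilon^{-\alpha/2})$. Summing over depths, each point lies in $O(\varepsilon^{-s\gamma-\alpha})$ nodes, and each query visits $O(\varepsilon^{-t\gamma-\alpha})$ nodes.

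This proves Theorem 3(a). With $s=t=1/6$, the node sets form the cover claimed in Theorem 4. ∎

## 5. Linear space: proof of Theorem 3(b)

We search a hierarchy of nets and abandon the search if it becomes too wide. The chain bound shows that one small subset of $P$ answers all abandoned queries.

**The nets.** Normalize $P$ as in Section 4.1. Queries with $w_P(u)=0$ are trivial. Let $U$ be a grid of spacing $\Theta(\varepsilon)$ on the boundary of $[-1,1]^d$. Rounding $\hat u$ to $U$ changes deficits by $O(\varepsilon)$. By (6), after rescaling $\varepsilon$ by a constant, it suffices to find, for a given $v\in U$, a point $p$ with $g(p,v)=O(\varepsilon)$.

Put $k=\lceil2D/\alpha\rceil$, $\beta=\varepsilon^{-1/k}$, and $\delta_i=\beta^{-i}$ for $0\le i\le k$. We may assume that $\varepsilon$ is small enough that $\beta\ge2\Lambda$. At level $i$, use the $\delta_i$-system
$$x(p)=(a(p),1),\qquad y_i(v)=\Big(-v,\ \delta_i+\max_{p\in P}\langle a(p),v\rangle\Big).$$
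Its inner products are $g(p,v)+\delta_i$. Choose nets of both sides, and regard them as subsets $X_i\subseteq P$ and $Y_i\subseteq U$. Give each point of $X_{i+1}$ a *parent* in $X_i$ that is close to it at level $i$.

Each $p^*\in X_i$ has $O(\beta^{2D})$ children. To see this, note that the level-$(i+1)$ inner products of any child are within a factor $\Lambda\beta$ of those of $p^*$. Consider the seminorm
$$\|\xi\|=\max_{v\in U}\frac{|\langle\xi,y_{i+1}(v)\rangle|}{\langle x(p^*),y_{i+1}(v)\rangle}.$$
The vectors $x(p)$ of the children have seminorm at most $\Lambda\beta$. Since they are separated at level $i+1$, their pairwise distances are at least $1/(\Lambda\beta)$. The standard packing bound gives the claim. The same argument gives $|X_0|=O(1)$, because all inner products at level $0$ lie in $[1,O(1)]$.

**The search.** The candidates at level $0$ are the points of $X_0$. At level $i$, let $S_i$ consist of the candidates whose value $\langle a(p),v\rangle$ is within $2\Lambda\delta_i$ of the best candidate's value. The children of $S_i$ are the candidates at the next level. We claim that
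$$\{p\in X_i:g(p,v)\le2\Lambda\delta_i\}\ \subseteq\ S_i\ \subseteq\ \{p\in X_i:g(p,v)\le3\Lambda\delta_i\}.\tag{9}$$

The first inclusion follows by induction: a point of $X_{i+1}$ with deficit at most $2\Lambda\delta_{i+1}\le\delta_i$ has a parent with deficit at most $2\Lambda\delta_i$. For the second, $X_i$ contains a point close to a maximizer. That point has deficit at most $\Lambda\delta_i$, so it lies in $S_i$. In particular, the best candidate has deficit at most $\Lambda\delta_i$.

Put $Q=\varepsilon^{-\gamma/2}$, and abandon the search as soon as some $|S_i|>Q$. The search takes time $O(Q\beta^{2D})=O(\varepsilon^{-\gamma/2-\alpha})$. If it is not abandoned, any point of $S_k$ is a correct answer.

**Abandoned searches.** Call $v^*\in Y_i$ *heavy* if more than $Q$ points $p\in X_i$ satisfy $g(p,v^*)+\delta_i\le4\Lambda^2\delta_i$. Apply Lemma 5 with $Z=Y=Y_i$ and $\kappa=4\Lambda^2$. Since $z\in Y_z$ for every $z$, there are $O(\delta_i^{-\gamma}/Q)$ heavy directions at level $i$.

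We use the kernel theorem of Agarwal, Har-Peled and Varadarajan [AHV04]. For $0<\eta\le1$, every finite nonempty set $F\subset\mathbb R^d$ has a subset of size $O(\eta^{-\gamma})$ that contains an answer to every $\eta$-extreme query. It can be computed in time $|F|(2/\eta)^{O(d)}$.

For each level $i$ and each heavy $v^*\in Y_i$, take such a subset of the cap
$$\{p\in P:g(p,v^*)\le\Lambda\delta_i\},$$
in the coordinates $a(p)$ and with $\eta=\varepsilon/\delta_i$. The union $P^\circ\subseteq P$ of these subsets has size
$$\sum_{i=0}^kO\big(\delta_i^{-\gamma}Q^{-1}(\delta_i/\varepsilon)^\gamma\big)=O(Q).$$

Suppose the search for $v$ is abandoned at level $i$, and let $v^*\in Y_i$ be close to $v$ at that level. By (9), $v^*$ is heavy. By closeness, its cap contains the maximizers of $v$, and every point of the cap has $g(p,v)=O(\delta_i)$. Hence $P^\circ$ contains a point with $g(p,v)=O(\varepsilon)$. The query finds one by scanning $P^\circ$, without having to identify $v^*$.

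We store only the hierarchy and $P^\circ$, which takes $O(kn)=O(n)$ space. Greedy construction of the nets and brute-force construction of the caps take time $n\varepsilon^{-O(d)}$. ∎

## 6. Proximity problems

Lift $p\in\mathbb R^d$ to $\tilde p=(p,|p|^2)\in\mathbb R^{d+1}$. Then
$$\langle\tilde p,(2q,-1)\rangle=|q|^2-|p-q|^2 .$$
Suppose all points of a set $S$ lie within distance $R$ of $q$. Then $\varepsilon$-extreme queries on the lifted set, in the directions $\pm(2q,-1)$, find nearest and farthest points of $S$ up to an additive error $\varepsilon R^2$ in squared distance. In dimension $d+1$, Theorem 3 applies with $\gamma=d/2$.

**Proof of Theorem 1.** We use a quadtree reduction in the style of [AMM09, AFM17a]. It needs two standard structures, each with space $O(n)$, preprocessing time $O(n\log n)$ and query time $O(\log n)$:

* A 2-approximate nearest neighbor structure [AMNSW98].
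* A compressed quadtree of $P$, scaled so that $P\subset[0,1)^d$, with cell queries [Har11, Chapter 2]. Its nodes $\nu$ correspond to the distinct nonempty sets $P_\nu$ cut out of $P$ by dyadic cubes. A cell query returns the node for a given cube, or reports that the cube is empty.

Let $\ell_\nu$ be the side of the smallest dyadic cube containing $P_\nu$, with $\ell_\nu=0$ for a single point. Form $S_\nu$ by descending from $\nu$ to the highest nodes $\mu$ with $\ell_\mu\le\varepsilon\ell_\nu$ and taking one point from each. Every point of $P_\nu$ is within distance $\sqrt d\,\varepsilon\ell_\nu$ of $S_\nu$.

Each node has at most $2^d$ children. Sides at least double from child to parent, so a given node is expanded during the descents of only $O(\log\frac1\varepsilon)$ ancestors. Hence $\sum_\nu|S_\nu|=O(n\log\frac1\varepsilon)$, and all the sets are found within the same time bound. Build the structure of Theorem 3(a) or 3(b) on each lifted set $S_\nu$.

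Given $q$, let $r=\operatorname{dist}(q,P)$. The first structure either finds that $q\in P$, or gives a power of two $\ell$ with $r\le\ell<4r$. The nearest neighbor lies in one of the $3^d$ dyadic cubes of side $\ell$ around $q$. For each nonempty one, locate its node $\nu$ and query $S_\nu$. All points involved lie within distance $2\sqrt d\,\ell$ of $q$, and $\ell_\nu\le\ell$. The best answer $p$ therefore satisfies
$$|p-q|^2\le(r+\sqrt d\,\varepsilon\ell)^2+4d\varepsilon\ell^2=(1+O(\varepsilon))\,r^2.$$
Rescaling $\varepsilon$ and $\alpha$ by constants gives both parts. ∎

**Proof of Theorem 2.** Use $s=t=1/6$ throughout.

*Diameter.* Build Theorem 3(a) on the lifted set $P$, and ask a farthest-point query from each point. Here $R$ can be taken to be the true farthest distance, so the relative error is $O(\varepsilon)$.

*Closest pair and Hausdorff distance.* The deterministic bounds follow from $O(n)$ queries to the structure of Theorem 1(a).

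For the randomized bound, let $r$ be the bichromatic closest-pair distance. Compute $\ell\in[r,2r]$ in expected time $O(n)$ [KM95], and hash the points into a grid of side $\ell$. Build Theorem 3(a) on the lifted red points of each cell. Query each blue point against the $3^d$ surrounding cells. The additive error in squared distance is $O(\varepsilon r^2)$.

*Bottleneck tree.* Let $b^*$ be the optimal bottleneck length. The minimum spanning tree of a linear-size 2-spanner gives $b\in[b^*,2b^*]$ in time $O(n\log n)$ [Har11, Chapter 3]. Take a grid whose cells have diameter $b/2$, and join the points of each cell by a path. For every two nonempty cells within distance $b$, add an approximate closest pair between them.

Each cell occurs in $O(1)$ such pairs, so this takes time $O(n\log n+T)$. The resulting graph has $O(n)$ edges, and its edges of length at most $(1+\varepsilon)b^*$ connect $P$. Return its minimum spanning tree. ∎

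**Convex intersection.** In [AFM18, Section 3], an approximate intersection query for two independently preprocessed polytopes, given by their points, is reduced to $\operatorname{polylog}(1/\varepsilon)$ approximate directional width queries. The reduction needs $O(n)$ extra preprocessing time. Each width query is answered by two extreme queries. Theorem 3(a) thus gives preprocessing time $O(n\varepsilon^{-(d-1)/12-\alpha})$ per polytope and query time $O(\varepsilon^{-(d-1)/12-\alpha})$. This removes the additive $\varepsilon^{-(d-1)/2}$ preprocessing term of [AFM18], at the price of slower queries and a larger cost per point.

## 7. The lower bound in Theorem 4

Let $m=\lfloor(d-1)/25\rfloor$. The claim is trivial if $m=0$, so assume $m\ge1$. Put $N=\lfloor\varepsilon^{-1/2}\rfloor$.

Octonion multiplication is a bilinear product on $\mathbb R^8$ that maps $\mathbb Z^8\times\mathbb Z^8$ into $\mathbb Z^8$ and satisfies $|ca|=|c||a|$. These are the only properties we use.

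**The instance.** Points are indexed by tuples $(a_j,b_j)_{j\le m}$, and queries by tuples $(c_j,e_j)_{j\le m}$, where
$$a_j,c_j\in\{1,\dots,N\}^8,\qquad e_j\in\{1,\dots,N^2\}^8,\qquad b_j\in\{-9N^2,\dots,9N^2\}^8 .$$
Let $U$ be the set of queries. Both $|P|$ and $|U|$ are $\Theta(N^{24m})$. For a point and a query, put
$$\Phi=\sum_j|b_j-c_ja_j-e_j|^2 .$$

Define bilinear maps $\phi$ and $\omega$ by $\langle b,ca\rangle=\langle\phi(a,b),c\rangle$ and $\langle e,ca\rangle=\langle a,\omega(c,e)\rangle$. Expanding gives
$$\Phi=\sum_j\Big(|b_j|^2+|e_j|^2+|a_j|^2|c_j|^2-2\langle b_j,e_j\rangle-2\langle\phi(a_j,b_j),c_j\rangle+2\langle a_j,\omega(c_j,e_j)\rangle\Big).$$

Give a point the $25m$ coordinates $\big(a_j,\,b_j,\,\phi(a_j,b_j),\,|a_j|^2\big)_{j\le m}$ and one more coordinate $\sum_j|b_j|^2$. Pad with zeros to dimension $d$. Each query then corresponds to a vector $u$ with
$$\langle p,u\rangle=\sum_j|e_j|^2-\Phi .$$

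Each query has exactly $N^{8m}$ maximizers, namely the points with $\Phi=0$. There is one for each choice of $(a_j)_j$, since the coordinates of $c_ja_j+e_j$ have absolute value at most $9N^2$. Also, $w_P(u)=O(N^4)$.

**One set of a cover.** Consider an $(\varepsilon,A,B)$-cover. For each query, fix the at most $B$ sets that it uses, omitting any set that contains no maximizer. Let $U_F$ be the set of queries that use $F$. Then $\Phi=O(\varepsilon N^4)=O(N^2)$ throughout $F\times U_F$.

Take two points of $F$ and two queries of $U_F$. The alternating sum of the four residuals $b_j-c_ja_j-e_j$ equals $\pm(c_j-c_j')(a_j-a'_j)$. Hence
$$|c_j-c'_j|\,|a_j-a'_j|=O(N).$$

Let $\Delta_j$ be the diameter of the set of values $a_j$ occurring in $F$, and let $\Delta'_j$ be the diameter of the set of values $c_j$ occurring in $U_F$. Each of $\Delta_j$, $\Delta_j'$ and $\Delta_j\Delta'_j$ is $O(N)$. Suppose $F$ contains $k$ distinct tuples $(a_j)_j$ and $U_F$ contains $k'$ distinct tuples $(c_j)_j$. Then
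$$kk'\le\prod_j(1+\Delta_j)^8(1+\Delta'_j)^8=O(N^{8m}).$$

When $\Phi=0$, the query together with $(a_j)_j$ determines the point. Likewise, the point together with $(c_j)_j$ determines the query. So the number of pairs in $F\times U_F$ with $\Phi=0$ is at most
$$\min(k|U_F|,\,k'|F|)=O\Big(N^{4m}\sqrt{|F|\,|U_F|}\Big).$$

**Summing.** We have $\sum_F|F|\le A|P|$ and $\sum_F|U_F|\le B|U|$. Every pair with $\Phi=0$ lies in some $F\times U_F$. By Cauchy–Schwarz,
$$N^{8m}|U|=O\Big(N^{4m}\sqrt{A|P|\cdot B|U|}\Big).$$
Since $|P|=O(|U|)$, we conclude that $AB=\Omega(N^{8m})=\Omega(\varepsilon^{-4m})$. ∎
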